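\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Rational Fano threefolds without cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

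\begin{abstract}
We prove that a general prime Fano threefold of genus seven contains no cylinder. These threefolds are smooth and rational, so this answers a question of Cheltsov, Park, Prokhorov and Zaidenberg in the negative, and confirms their conjecture on genus seven for the general member of the family.
\end{abstract}

\maketitle

We work over the field of complex numbers.

\section{Introduction}

\subsection{Cylinders}

A Zariski open subset of a projective variety $X$ is called a cylinder if it is a product $\mathbb{A}^1\times Y$ with $Y$ affine. Cylinders govern additive group actions on affine cones. For instance, if $X$ is smooth of Picard rank one, then the affine cone over $X$ has a non-trivial $\mathbb{G}_a$-action exactly when $X$ contains a cylinder (\cite{KPZ13}).

All smooth rational surfaces contain cylinders (\cite{KPZ11}). I.~Cheltsov, J.~Park and J.~Won used singularities of log pairs to show that many singular rational surfaces contain none, and that many polarizations of smooth del Pezzo surfaces admit no polar cylinder (\cite{CPW16}, \cite{CPW17}). It is then natural to ask whether a smooth rational variety must contain a cylinder (\cite{CDP}), and in particular to ask the following.

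\begin{question}[{\cite[Question~1.3]{CPPZ}}]\label{question}
Is there a cylinder in every smooth rational Fano variety?
\end{question}

\subsection{Cylinders in Fano threefolds}

A smooth Fano threefold with a cylinder is rational. A smooth Fano threefold $X$ is called prime of genus $g$ if $\mathrm{Pic}(X)=\mathbb{Z}K_X$ and $-K_X^3=2g-2$. It is rational for $g=7,9,10,12$ (\cite{IP}). T.~Kishimoto, Yu.~Prokhorov and M.~Zaidenberg found cylinders for $g=12$ and for special threefolds with $g=9,10$ (\cite{KPZ11}, \cite{KPZ14}). N.~Virin then found them in all threefolds with $g=9,10$ (\cite{Vir}). The expectation in genus $7$ is different.

\begin{conjecture}[{\cite[Conjecture~3.13]{CPPZ}}]\label{conjecture}
Prime Fano threefolds of genus $7$ contain no cylinders.
\end{conjecture}

Recently E.~Alves da Silva, F.~Figueroa, J.~Moraga and J.~I.~Y\'a\~nez proved that genus $7$ is the only possible exception among the $88$ families of smooth Fano threefolds with rational general member: the members of the other $87$ families contain cylinders (\cite{AFMY}). They also proved that a general threefold of genus $7$ is not of cluster type. Being of cluster type is stronger than containing a cylinder, and they left the existence of cylinders open.

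\section{Main Results}

\subsection{Mobile linear systems}

We write $A(v)$ for the log discrepancy of a valuation $v$. The following is a version, for mobile linear systems, of the obstruction used in \cite{KPZ11} and \cite{CPW17}.

\begin{lemma}\label{lemma:cylinder}
Let $X$ be a smooth Fano threefold with $\mathrm{Pic}(X)=\mathbb{Z}K_X$. If $X$ contains a cylinder, then there is a mobile linear system $\cM\subset|-nK_X|$ such that $(X,\frac1n\cM)$ is not log canonical.
\end{lemma}

\begin{proof}
Let $\mathbb{A}^1\times Y$ be the cylinder, and let $\cM$ be the pencil given by a non-constant function on $Y$. Let $v$ be the order of vanishing along $\{\infty\}\times Y$. The map $\PP^1\times Y\dashrightarrow X$ is regular near a general fiber $F\cong\PP^1$. Intersecting $F$ with the pull-backs of $\cM$ and $K_X$, we get $\frac1nv(\cM)=-K_X\cdot F=A(v)+1$.
\end{proof}

\subsection{Main Theorems}

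\begin{theorem}\label{theorem:lc}
Let $X$ be a general prime Fano threefold of genus $7$. Then $(X,\frac1n\cM)$ is log canonical for every $n$ and every mobile linear system $\cM\subset|-nK_X|$.
\end{theorem}

This is sharp, since $X$ has a pencil of hyperplane sections singular along a line. The property in Theorem~\ref{theorem:lc} is a weak form of birational superrigidity considered in \cite{SZ}. The argument in \cite{AFMY} also bounds mobile linear systems, but only along log canonical places of certain anticanonical divisors.

Lemma~\ref{lemma:cylinder} and Theorem~\ref{theorem:lc} give our main result.

\begin{theorem}\label{theorem:main}
A general prime Fano threefold of genus $7$ contains no cylinder. In particular, the answer to Question~\ref{question} is negative already in dimension three.
\end{theorem}

Here general means lying in a dense Zariski open subset of the family. The proof uses generality in an essential way, and we make no claim about Conjecture~\ref{conjecture} for special members. Together with \cite{AFMY}, the theorem settles the general member of every family.

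\begin{corollary}
A general member of a family of smooth Fano threefolds contains a cylinder if and only if it is rational and is not a prime Fano threefold of genus $7$.
\end{corollary}

By \cite{KPZ13} we also obtain the following.

\begin{corollary}
The affine cone over a general prime Fano threefold of genus $7$ has no non-trivial $\mathbb{G}_a$-action.
\end{corollary}

Theorem~\ref{theorem:lc} is proved in Section~\ref{section:absence}. As in the method of maximal singularities (\cite{IM}, \cite{Corti}), we study the self-intersection of $\frac1n\cM$, which is a cycle of degree $12$. The usual multiplicity estimates are too weak in this degree, mainly because of lines and conics. We project the cycle to a surface, following T.~de~Fernex, L.~Ein and M.~Musta\c{t}\u{a} (\cite{dFEM}). To remove a line from the cycle, we contract it locally together with the nearby lines. To remove two intersecting lines, we project along the nearby conics.

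\section{Lines and conics}

\subsection{The spinor model}

Let $V$ be a vector space of dimension $5$, and identify $\Lambda^4V$ with $V^*$. The spinor tenfold $\Sigma\subset\PP(\mathbb{C}\oplus\Lambda^2V\oplus\Lambda^4V)$ consists of the points $(s,\omega,q)$ with $2sq=\omega^2$ and $\iota_q\omega=0$. Prime Fano threefolds of genus $7$ are the transversal sections $X=\Sigma\cap\PP(W)$ with $\dim W=9$ (\cite{Muk}). From now on $W$ is a general point of the $63$-dimensional Grassmannian.

The threefold $X$ is cut out by quadrics and contains no surface of degree less than $12$. Its Hilbert scheme of conics is a smooth surface (\cite[Proposition~2.3.6]{KPS}), so a smooth conic has normal bundle $\OO^2$ or $\OO(1)\oplus\OO(-1)$.

A given point $P\in X$ may be taken to be $(1,0,0)$. Then $W$ is spanned by $P$, the tangent space $T\subset\Lambda^2V$, and the graph of a linear map $\psi\colon\Lambda^4V\to\Lambda^2V/T$. The linear forms in $q$ give hyperplane sections singular at $P$. Their base locus is the union of $P$ and the lines through $P$. These lines correspond to the points $u\in\PP(T)$ with $u^2=0$.

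When $q\neq0$ is fixed up to scalar, the equations of $X$ become linear equations and a single quadratic one. Hence the curves in a fiber of $q\colon X\dashrightarrow\PP^4$ lie in a single conic through $P$. A smooth conic with tangent direction $u$ at $P$ lies in the fiber over $u^2$. Intersecting with the sections whose quadratic part vanishes at $u$, we obtain the following.

\begin{lemma}\label{lemma:point}
Let $C\subset X$ be an irreducible curve of degree $d\ge2$, let $\tilde C$ be its proper transform on the blow up of $P$, and let $u\in\PP(T)$. Then $2\mult_PC\le d$. Moreover, $2\mult_PC+\mult_u\tilde C\le d$ unless $C$ is a conic with tangent direction $u$. At most one line or smooth conic has tangent direction $u$.
\end{lemma}

\subsection{Lines}

A \emph{neighbour} of a line $L$ is another line that meets it.

\begin{lemma}\label{lemma:pencil}
Every line $L\subset X$ has normal bundle $N_L=\OO\oplus\OO(-1)$. Thus $\PP(N_L)$ is the blow up of a plane $\Pi$ at a point $e_0$. There is a pencil $\cF_L$ of hyperplane sections singular along $L$ whose base locus consists of $L$ and its neighbours. The neighbours correspond bijectively to the base points of $\cF_L$ on $\PP(N_L)$. The pencil induces a pencil of cubics through $e_0$ on $\Pi$, with finite base scheme $\Xi$, and
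\begin{itemize}
\item either $\Xi$ is reduced and contains at most one collinear triple;
\item or $\Xi$ consists of a double point and seven simple points, and no line meets it in length $3$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $V=U\oplus\mathbb{C}^2$. In coordinates $s,t,d_1,d_2\in\mathbb{C}$, $b_1,b_2\in U$, $c_1,c_2\in U^*$, the equations of $\Sigma$ are
\[
sc_2-tc_1=b_1\wedge b_2,\quad sd_i=\langle c_1,b_i\rangle,\quad td_i=\langle c_2,b_i\rangle,\quad c_1\wedge c_2=d_2b_1-d_1b_2,
\]
and we may take $L=\{b=c=d=0\}$. The pairs $(L,W)$ form a family of dimension $15+49=64$. So we may discard invariant conditions of codimension $2$ on $W\supset L$.

The forms $d_1,d_2$ vanish doubly along $L$. They are independent on $W$ by transversality, and we let $\cF_L$ be their pencil. Outside codimension $2$, the $5$-dimensional image of $W\cap\{d=0\}$ in the $(b,c)$-space is a graph $b=\varphi(c)$ over a hyperplane $\langle c_1,n_1\rangle+\langle c_2,n_2\rangle=0$ with $n_1,n_2$ independent. Normal vectors to $L$ at $(s:t)$ have $c=(su,tu)$ with $u\in U^*$ and $\langle u,sn_1+tn_2\rangle=0$. This gives $N_L$ and $\Pi=\PP(U^*)$.

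The leading term of $d_i$ along $L$ is $\langle u,\varphi_i(su,tu)\rangle$. Putting $d=0$ in the equations, we see that the base locus of $\cF_L$ consists of $L$ and one line for each common zero of these two terms. Substituting $(s,t)=(\langle u,n_2\rangle,-\langle u,n_1\rangle)$, we get a linear surjection from the space of maps $\varphi$ onto the space of pairs of cubics through $e_0$.

Pairs with a common component have codimension at least $2$. Each of the other excluded configurations contains a subscheme of length at most $7$ through $e_0$ that is special in codimension at least $2$. Such a subscheme imposes independent conditions on cubics. So these configurations also have codimension at least $2$.
\end{proof}

The lines close to $L$ sweep out a smooth analytic surface $\cS_L\supset L$ with $\cS_L\cdot L=-1$. We write $kL$ for the multiple of $L$ on $\cS_L$.

\begin{definition}
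A neighbour $L'$ of $L$ is \emph{double} if $L$ is tangent to $\cS_{L'}$, \emph{tangent} if $L'$ is tangent to $\cS_L$, and \emph{ordinary} otherwise.
\end{definition}

Let $e_i\in\Pi$ be the point given by a neighbour $L_i$. Then $L_i$ is tangent if and only if $e_i=e_0$, and in this case $\Xi$ is non-reduced at $e_0$. If $L$ meets $\cS_{L_i}$ with multiplicity $k$, then the members of $\cF_L$ contain $kL_i$, since they meet it doubly. This gives a base point of length at least $k$ on $\PP(N_L)$. Two neighbours through the same point of $L$ give a subscheme of $\Xi$ of length $3$ on a line through $e_0$. Lemma~\ref{lemma:pencil} therefore has the following consequence.

\begin{corollary}\label{corollary:lines}
A line $L$ has at least six ordinary neighbours and at most eight neighbours, a double one being counted twice. At most one neighbour is not ordinary. Such a neighbour is not both double and tangent, and its order of contact is $2$. If it exists, then the neighbours meet $L$ at distinct points. At most three lines pass through a point of $X$.
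\end{corollary}

\subsection{Degree estimates}

Let $B$ be a reduced curve and let $C\not\subset B$ be an irreducible curve. Denote by $\mu_B(C)$ the sum of the orders of the ideal $I_B$ on all branches of $C$. Denote by $\mu^P_B(C)$ the same sum over the branches at $P$. We extend both to cycles by linearity.

If $L'$ is a double neighbour of $L$, let $\mu^*(C)$ be the sum of the orders of $I_L\cap I_{2L'}$ on the branches of $C$ that meet $L'$.

\begin{lemma}\label{lemma:degree}
Let $C$ be an irreducible curve of degree $d$.
\begin{enumerate}
\item Let $L_1,L_2$ be distinct neighbours of $L$. If $C$ is neither $L$ nor a neighbour of $L$, then
\[
2\mu_L(C)\le\mu_L(C)+\mu_{L+L_1}(C)\le\mu_{L+L_2}(C)+\mu_{L+L_1}(C)\le d.
\]
If $d\ge2$, then $\mu_{L+L_1}(C)\le\frac23d$.
\item Let $L'$ be a double neighbour of $L$, and let $C\ne L,L'$. Then $\mu^*(C)+\mu_L(C)\le d$. If $C$ is not a neighbour of $L'$, then $\mu^*(C)+2\mu_{L+L'}(C)\le2d$.
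\end{enumerate}
\end{lemma}

\begin{proof}
For (1), intersect $C$ with a general member of $\cF_L$ on the blow up of $L$, where $L_1$ and $L_2$ become disjoint. The last claim of (1) follows by applying this to both $L$ and $L_1$, since $\mu_{L+L_1}\le\mu_L+\mu_{L_1}$.

For (2), choose coordinates at $L\cap L'$ with $I_L=(x_1,x_3)$ and $I_{2L'}=(x_2^2,x_3)$. We see that the members of $\cF_L$ lie in
\begin{equation}\label{equation:ideal}
I_L^2\cap I_{2L'}=I_L\cdot(I_L\cap I_{2L'}).
\end{equation}
This proves the first inequality, which is trivial for neighbours of $L$. Adding $\mu_{L+L'}(C)+\mu_{L'}(C)\le d$ gives the second.
\end{proof}

\subsection{Points on lines}

\begin{lemma}\label{lemma:general}
Suppose that exactly $k$ lines $L_0,\dots,L_{k-1}$ pass through $P$.
\begin{enumerate}
\item If $k=1$, then only finitely many conics pass through $P$.
\item If $k=2$, then no smooth conic is tangent at $P$ to both $\cS_{L_0}$ and $\cS_{L_1}$.
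\item If $k=3$, then no smooth conic is tangent at $P$ to any $\cS_{L_i}$. No conic in $\PP(T)$ touches the three lines $\PP(T_P\cS_{L_i})$ at the points $\PP(T_PL_i)$. There is a pencil of hyperplane sections of multiplicity at least $3$ at $P$ whose base curves are lines or conics through $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_i$ be the direction of $L_i$. The scheme $\{u^2=0\}\subset\PP(T)$ is reduced, because a non-zero section of $N_{L_i}$ has no zeros. The triples $(P,T,\psi)$ form a family of dimension at most $10+(21-k)+35=66-k$. So for fixed $T$ we may discard conditions of codimension $4-k$ on $\psi$.

Call $u\in\PP(T)$ good if it is none of the $u_i$ and is not collinear with two of them. The description of the fibers of $q$ shows that tangent directions of smooth conics are good. Let $u$ be good and put $q=u^2$. Then $u$ spans the kernel of $\iota_q$ on $T$, since a line in this kernel would meet $\{u^2=0\}$ in length $2$. It follows that multiplication by $u$ is injective on $T$, and that $u\mapsto u^2$ is injective on good points.

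A conic with tangent direction $u$ exists only if $\iota_q\psi(q)\in\iota_qT$. This imposes two linear conditions on $\psi(u^2)$. Deforming $L_i$ to first order, we see that $u$ is tangent to $\cS_{L_i}$ if and only if $\lambda_i(\psi(u_iu))=0$. Here $\lambda_i$ is the linear form with kernel $T+\{\omega:u_i\omega=0\}$.

In (2) we have $4$ independent conditions on $\psi$ for each $u$, and in the first claim of (3) we have $3$. As $u$ moves in a plane, these claims follow. For $k=3$ the forms $\lambda_i$ are pairwise independent. So the six numbers $\lambda_i(\psi(u_iu_j))$ are arbitrary, which gives the second claim of (3).

For $k=1$ the points $u^2$ sweep out a cubic surface. Suppose that conics exist for a curve of such points. If this curve is not a line, a general triple of its points imposes $6$ conditions. Triples on the surface have $6$ parameters and triples on the curve have $3$, so the codimension is at least $3$. If the curve is a line, it imposes at least $4$ conditions and moves in at most one parameter. This proves (1).

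Finally, for $k=3$ take the linear forms in $q$ that vanish on $\langle u_0u_1,u_0u_2,u_1u_2\rangle$. For every $q$ in this subspace, $\iota_q$ has a non-zero kernel on $T$. So every base point with $q\neq0$ lies on a conic through $P$.
\end{proof}

\section{The main obstructions}

\subsection{Valuations on surfaces}

Let $w$ be a divisorial valuation centered at a smooth point of a surface. We always put $a=A(w)$ and $m=w(\fm)$, and we rescale valuations freely. Suppose that $m=1$. We use the following facts from \cite[Chapter~3]{FJ}.

In the valuative tree, the multiplicity valuation is joined to $w$ by a path $w_s$, $1\le s\le a-1$, with $A(w_s)=s+1$. For a branch $D$, the function $w_s(D)$ starts at $\mult D$. It grows with slope at most $\mult D$ while the path \emph{follows} $D$, and is constant afterwards. We say that $D$ is \emph{followed} if $w(D)>\mult D$. A smooth branch $B$ is followed with slope $1$ up to $s=w(B)$, and $w_s(D)\le D\cdot B$ in this range. Hence
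\begin{equation}\label{equation:tree}
w(D)\le(a-m)\mult D,\qquad w(D)\le(a-w(B))\,(D\cdot B).
\end{equation}
We often use the following remark without comment. If $w(D)>4a$ and $w_s(D)$ has slope at most $4$ for $s>s_0$, then $w_{s_0}(D)>4(s_0+1)$.

\subsection{Projections}

For a top form $\Omega$ and $v=c\ord_G$, put $A_v(\Omega)=c(1+\ord_G\Omega)$. This number is unchanged under finite covers, and
\begin{equation}\label{equation:forms}
A_v(df_1\wedge\dots\wedge df_k)\ge v(f_1)+\dots+v(f_k).
\end{equation}
Part (1) of the next lemma is a valuative refinement of the codimension two case of \cite[Theorem~1.1]{dFEM}.

\begin{lemma}\label{lemma:resultant}
Let $\pi\colon Y\to S$ be a smooth map from a threefold to a smooth surface germ. Let $v$ be a divisorial valuation centered at a point over the origin, let $w$ be its restriction to $S$, and put $\rho=A(v)-a$. Let $M_1,M_2$ be effective $\mathbb{Q}$-divisors without common components such that $v(M_i)\ge\alpha>0$. Put $D=\pi_*(M_1\cdot M_2)$.
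\begin{enumerate}
\item If $Y$ is a germ and no $M_i$ contains the central fiber, then $\alpha^2\le\rho\,w(D)$. Also $v(f)\le\rho$ whenever $f$ restricts to a coordinate on the central fiber.
\item If $Y=S\times\PP^1$ and each $M_i$ has degree $2$ on the fibers, then $w(D)\ge4(\alpha-\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a fiber coordinate at the center. Let $K$ be an algebraic closure of the field of functions on $S$, and extend $v$ to $K(x)$. The valuation $w$ is divisorial, so there are $t_1,t_2$ with $A_w(d\log t_1\wedge d\log t_2)=0$. Applying \eqref{equation:forms} to $t_1,t_2,x-c$, we get $v(x-c)\le\rho$ for all $c\in K$. By Weierstrass preparation this gives the claim on $f$.

Let $nM_1$ and $nM_2$ be given by polynomials $f_1,f_2$ in $x$. Their resultant defines $n^2D$. Factor each polynomial over $K$ into a constant and linear factors whose coefficients have minimal value $0$. Denote the values of the linear factors by $\rho_i,\rho'_j\in[0,\rho]$. The determinant of two factors has value at least $\min(\rho_i,\rho_j')$.

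In (1) we take Weierstrass polynomials, and sum the inequalities $\min(\rho_i,\rho'_j)\ge\rho_i\rho'_j/\rho$. In (2) we sum the inequalities $\min(\rho_i,\rho'_j)\ge\rho_i+\rho'_j-\rho$. Including the constants, we obtain $n^2w(D)\ge2n(v(f_1)+v(f_2))-4n^2\rho$.
\end{proof}

For a general projection of a germ, we denote the image of a cycle $C$ by $\bar C$. For finitely many given curves, the projection preserves multiplicities, also after one blow up. Moreover $m=v(\fm)$, and for smooth $B$ we have $w(\bar B)=v(I_B)$ and $\bar C\cdot\bar B=\mu_B(C)$. A branch is followed only if its tangent direction is the center of $v$ on the blow up of the point.

\subsection{The obstruction at a point}

For the rest of the article, suppose that $(X,\frac1n\cM)$ is not log canonical for a mobile system $\cM\subset|-nK_X|$. Let $nM_1,nM_2$ be general members of $\cM$. There is a divisorial valuation $v$ with
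\[
v(M_i)>A:=A(v).
\]
After a small perturbation, we may assume that its center is a point $P$.

The effective cycle $Z=M_1\cdot M_2$ has degree $12$. Let $z_C$ be the coefficient of a curve $C$ in $Z$. Let $\lambda$ be the sum of the coefficients of the lines through $P$. Let $N$ be the cycle obtained from $Z$ by deleting all lines.

For a general projection of the germ $(X,P)$, Lemma~\ref{lemma:resultant} gives
\begin{equation}\tag{P}\label{P}
E:=w(\bar Z)-4a>\frac{(\rho-a)^2}{\rho}\ge\frac34\rho-a,\qquad\rho=A-a.
\end{equation}
We may also assume that $v(\cS_L)\le\rho$ for each line $L\ni P$.

\begin{lemma}\label{lemma:depth}
\begin{enumerate}
\item If $E\le\eps(3-a)$ with $0<\eps\le1$, then $\rho<3+\eps$.
\item Let $B\ni P$ be a smooth curve with $v(I_B)=1$, $z_B=4+\delta$ and $\mu_B^P(Z-z_BB)\le4-h$. Then $\xi=a-1>0$ satisfies $h\xi<\delta$ and
\[
(A-2-2\xi)^2<(A-1)(\delta-h\xi),\qquad 3(A-2)<1+4\delta+(7-4h)\xi.
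\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $a<3$. If $\rho\ge3+\eps$, then $E>\frac14(\eps+3-a)^2\ge\eps(3-a)$. In (2) we have $E\le\delta-h\xi$ by \eqref{equation:tree}, and we substitute this into \eqref{P}.
\end{proof}

\subsection{The obstruction at a line}

By \cite{FN}, the ruling of $\cS_L$ can be contracted in an analytic neighbourhood of $L$, or of the union of $L$ and a neighbour. We get a smooth threefold $X_L$. The surface $\cS_L$ goes to a smooth curve $\gamma$, and $L$ goes to a point $o$.

We have $\PP(T_oX_L)=\Pi$, and $e_0$ is the direction of $\gamma$. A curve $C$ acquires multiplicity $\mu_L(C)$ at $o$. Since $M_i\cdot L=1$, the contraction is crepant for $(X,M_i)$. The new intersection cycle is $\gamma+Z'$, where $Z'$ is the image of $Z-z_LL$. So if $P\in L$, a general projection at $o$ gives
\begin{equation}\tag{L}\label{L}
w(\bar\gamma+\bar Z')>4a,\qquad m=v(I_L),\qquad w(\bar\gamma)=v(\cS_L).
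\end{equation}
A neighbour that is not tangent can be followed only if it contains $P$.

\subsection{The obstruction at two lines}

Let $L'$ be an ordinary or double neighbour of $L$, and suppose that $P\in L\cup L'$. Let $B\subset X_L$ be the image of $L'$. Its normal bundle is the elementary transform of $N_{L'}$ in the direction of $L$. This is $\OO^2$ if $L'$ is ordinary, and $\OO(1)\oplus\OO(-1)$ if $L'$ is double.

By \cite{Kod}, the deformations of $B$ form a family $\pi\colon S\times\PP^1\to S$ over a smooth surface germ. Let $e$ be its evaluation map. For a curve $C$ put $D_C=\pi_*e^*C$, and put
\[
\Delta=D_\gamma,\qquad D=\sum_{C\ne L,L'}z_CD_C.
\]

Suppose that $L'$ is ordinary. Then $e$ is an isomorphism onto a neighbourhood of $B$. We get a conic bundle on a neighbourhood of $L\cup L'$ in $X$, with $\pi^*\Delta=\cS_L+\cS_{L'}$. At the node it has the form $(x_1x_2,x_3)$. Lemma~\ref{lemma:resultant}(2) gives
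\begin{equation}\tag{C}\label{C}
w(\Delta+D)>4a,\qquad m=v(I_{L+L'}),\qquad\mult D_C=\mu_{L+L'}(C).
\end{equation}
Moreover $a\le A$ by \eqref{equation:forms}. For any other line $K$, Corollary~\ref{corollary:lines} gives $D_K\cdot\Delta\le2$.

For a double neighbour the map $e$ is ramified, and we need the following substitute.

\begin{lemma}\label{lemma:ramified}
Let $L'$ be a double neighbour of $L$. There are a smooth curve $J\subset S$, a \emph{special point} of $L'$ lying on no other line, and a valuation $w$ on $S$ with the following properties. Put $j=w(J)$ and $\eta=a-m-j\ge0$.
\begin{enumerate}
\item $w(\Delta+D)+z_{L'}\,j>4(m+2j+\eta)$, and $m+2j+\eta\le A_{X_L}(v)$.
\item The curves $\Delta$ and $D_K$, where $K$ is any other line meeting $L\cup L'$, are smooth and transversal to $J$. In particular their values are at most $m+\eta$. Those coming from $\gamma$ and from neighbours of $L$ have pairwise contact $2$. All other pairs are transversal.
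\item For $C\neq L,L'$ we have $w(D_C)\le(2j+\eta)\mu_{L+L'}(C)$ and $w(D_C)\le(j+\eta)\deg C$.
\item Let $v(I_B)=1$. If $P$ is not special and $j>m$, then $m=1$. If $P$ is special, then $m\ge k-1$, where $k=\min(v(\cS_{L'}),2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The special point.} Since $K_{X_L}\cdot B=-2$, the ramification divisor of $e$ is $\pi^*J$ for a curve $J\subset S$. Near a point of $B$ choose coordinates $(t,x,y)$ such that $B=\{x=y=0\}$ and $\{x=0\}$ is tangent to $\OO(1)$ along $B$. Away from $o$ we take $\{x=0\}=\cS_{L'}$.

The family is given by $y=Y(t,\sigma)$ and $x=G(t,\sigma)$, where $\sigma\in S$ and $G$ vanishes doubly at $\sigma=0$. The linear part $\alpha_t$ of $Y$ defines an isomorphism $B\to\PP(T_0^*S)$. Choose a function $\beta$ on $S$ such that $(t,y,\beta)$ are local coordinates on $S\times\PP^1$. Then
\[
G\in(y,\beta)^2,\qquad G|_{y=0}=\beta^2h(t,\beta),\qquad\pi^*J=\{\partial G/\partial\beta=0\}.
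\]
Thus $h(t,0)\ne0$ if and only if $J$ is smooth and transversal to $\{\alpha_t=0\}$.

This holds at $o$. Indeed, $\gamma$ is transversal to $\{x=0\}$, the curve $\Delta$ parametrizes the lines of $\cS_{L'}$, and the point where they meet $\gamma$ moves to order $L\cdot\cS_{L'}=2$. So $J$ is smooth, and $h(t,0)$ has exactly one zero on $B$, which is simple. We call it the special point.

The spaces $W\supset L'$ for which $L'$ has a tangent neighbour form an irreducible family of codimension $1$. Its cover of degree $7$ given by the choice of another neighbour is also irreducible. This is because a tangent direction at $e_0$ and one more point impose independent linear conditions on $\varphi$. The seven neighbours meet $L'$ at distinct points, so they cannot all contain the special point. By irreducibility, none of them does for a general member of the family. Hence this happens only in codimension $2$, and not on our $X$.

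\medskip
\textbf{Step 2.} \emph{Proof of} (2). A smooth branch transversal to $\{x=0\}$ at the point $t$ gives a smooth curve on $S$ tangent to $\{\alpha_t=0\}$. At a non-special point, two such curves have contact $2$ if the slopes $y/x$ of the branches differ.

This applies to $\gamma$ and to the neighbours of $L'$ other than $L$. The line $\{x=0\}\subset\Pi$ contains the double point of $\Xi$. So by Lemma~\ref{lemma:pencil} it also applies to the other neighbours of $L$, and all the slopes at $o$ differ.

\medskip
\textbf{Step 3.} \emph{Proof of} (3), \emph{for any} $w$. Let $(t(\tau),x(\tau),y(\tau))$ be a branch on which $I_B$ has order $\mu$. We may assume that $\ord y=\mu$. Its curve on $S$ is defined by the product of the functions $g=G(t(\tau),\sigma)-x(\tau)$ over the $\mu$ roots $\tau$ of $y(\tau)=Y(t(\tau),\sigma)$. For each root,
\[
d_\sigma Y\wedge d_\sigma G=(\tau y'-\tau t'Y_t)\,d\log\tau\wedge dg.
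\]
The factor in brackets has value at least $m$. So $a+j\ge m+w(g)$ by \eqref{equation:forms}, which gives the first inequality.

Now let $w$ be the multiplicity valuation. Then $w(g)\le2$. If $\ord x<2\mu$, then $w(g)=\ord x/\mu$. So the curve on $S$ has multiplicity at most the order of $(x,y^2)$ on the branch. The pull-back of $(x,y^2)$ to $X$ contains the ideal \eqref{equation:ideal}. Intersecting with $\cF_L$, and using (2) for neighbours of $L$, we get $\mult D_C\le\deg C$. The second inequality follows from \eqref{equation:tree}.

\medskip
\textbf{Step 4.} \emph{The choice of} $w$. The only horizontal component of $e^*B$ is $\{y=h=0\}$. So $D_B$ is a smooth curve tangent to $J$; let $Q$ be its equation. Let $\tilde v$ be an extension of $v$ to $S\times\PP^1$, and let $w$ be its restriction to $S$. Then $A_{X_L}(v)=A(\tilde v)+j$. Lemma~\ref{lemma:resultant}(2) gives (1), provided that $w(Q)\le j$.

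The map $e$ is finite at the center of $v$, by Step~1 and Lemma~\ref{lemma:general}(1). The extensions $\tilde v$ are given by the roots $\beta_i$ of positive value of $\Phi(\beta)=G(t,y,\beta)-x$. We need a root with $v(Q(\beta_i))\le v(\Phi'(\beta_i))$.

At a non-special point, $\Phi$ has two roots and $Q$ has one. At the special point, $Q|_{y=0}$ has multiplicity $2$ and is divisible by $\beta h$. After multiplying $Q$ by a unit we get $G-\beta Q\in y\cdot(y,\beta)$. So again $\Phi$ has one more root than $Q$.

Suppose that $P$ is special and $k>1$. Then $v(y)=1$. For $0<c\le k-1$, let $v_c$ be the monomial extension of $v$ with $v_c(\beta)=c$. We have $v_c(\Phi-\beta Q)\ge1+c$. The coefficients of $\beta$ in $\Phi$ and in $\beta Q$ are unit multiples of $y$, so $v_c(\Phi)$ and $v_c(\beta Q)$ are at most $1+c$. Hence $v_c(\Phi)=v_c(Q)+c$. It follows that the disc $v(\beta)\ge k-1$ contains one more root of $\Phi$ than of $Q$. In this case we keep only the roots in this disc.

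In all cases, near the roots that we keep, $\Phi/Q$ equals $\prod(\beta-\beta_i)/\prod(\beta-\beta'_l)$ up to a factor of value $0$. The Lagrange identity
\[
\sum_i\frac{\prod_l(\beta_i-\beta_l')}{\prod_{l\ne i}(\beta_i-\beta_l)}=1
\]
then gives the required root.

Finally, $m=\min(v(y),v(\beta_i))$, which proves (4) at the special point. At a non-special point, $y$ and the equation of $J$ generate $(y,\beta)$. So $j>m$ implies $v(y)=m$, while $v(x)\ge2m$. Hence $m=v(I_B)=1$.
\end{proof}

\section{Absence of cylinders}\label{section:absence}

\subsection{First reductions}

\begin{lemma}\label{lemma:conic}
If $B$ is a smooth conic through $P$, then $z_B\le4$.
\end{lemma}

\begin{proof}
Suppose that $z_B=4+\delta$ with $0<\delta\le2$. Put $R=Z-z_BB$ and $v(I_B)=1$. The plane of $B$ meets $X$ only in $B$, so $\mu:=\mu_B(R)\le\deg R=4-2\delta$.

Blow up a general curve germ through a general point of $B$. Let $G$ be the exceptional surface and let $f$ be its fiber over that point. Then $Z$ becomes $Z+z_Bf$, and the normal bundle of $B$ becomes $\OO\oplus\OO(-1)$.

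Contract the surface $\cS_B$ as we did for lines, and put $u=v(\cS_B)$. The log discrepancy of $v$ becomes $A+u$, and the values of the $M_i$ exceed $A+2u$. The cycle becomes $4\gamma+z_Bf+R$, with $\mult_oR=\mu$. The image of $G$ is a smooth surface of value $u$ that contains $\gamma$ and $f$.

Project by the equation of this surface and a general function. Then $m=1$ and $u\le a-1$. Lemma~\ref{lemma:resultant}(1) gives, for every real $c$,
\[
2c(A+2u)-c^2(A+u-a)\le\frac{(A+2u)^2}{A+u-a}<(4+z_B)u+\mu(a-1).
\]
Take $c=3-\delta/4$, so that $z_B+\mu\le4(c-1)$. Then
\[
c^2a<c(c-2)A+\big((c-2)^2+z_B\big)u+\mu(a-1)\le c(c-2)A+c^2(a-1).
\]
Thus $A>c/(c-2)$, that is, $4(A-3)>\delta(A-1)$. On the other hand, Lemma~\ref{lemma:depth}(2) with $h=2\delta$ gives $\xi<\frac12$ and
\[
4(A-3)(1-2\xi)\le(A-2-2\xi)^2<\delta(A-1)(1-2\xi).
\]
This is a contradiction.
\end{proof}

In \eqref{P}, put $m=1$ and $s=a-1$. Let $C$ be a component of $N$ that is not a followed conic. Let $\mu_0$ and $\mu_1$ be the multiplicities of $\bar C$ at the first two centers of $w$. Then $w(\bar C)\le s\mu_0$ and $w(\bar C)\le\mu_0+\mu_1\max(1,s-1)$. By Lemma~\ref{lemma:point},
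\begin{equation}\label{equation:third}
w(\bar C)\le\Big(\frac12+\frac{s-1}3\Big)\deg C.
\end{equation}
Indeed, for $s\le2$ we get $w(\bar C)\le\frac{s}{s+1}\deg C$, and for $s\ge2$ we use $3\mu_1\le\deg C$.

\begin{lemma}\label{lemma:lambda}
We have $\lambda>4$.
\end{lemma}

\begin{proof}
Suppose that $\lambda\le4$. At most one line or conic $B$ is followed in \eqref{P}. Put $s_0=w(\bar B)$, or $s_0=1$ if there is none. Let $g$ be the maximum of $w(\bar C)/\deg C$ over the components $C\neq B$ of $N$. Then $12g\le4(s+1)$ and $2g\le s$.

If no conic is followed, then $2g\le s+1-s_0$ by \eqref{equation:tree} and Lemma~\ref{lemma:degree}. So
\[
w(\bar Z)\le\lambda s_0+(12-\lambda)g\le\max(12g,\,4s_0+8g)\le4a.
\]
If $B$ is a conic, then $g\le s+1-s_0$ and $z_B\le4$. So
\[
w(\bar Z)\le\lambda+z_Bs_0+(12-\lambda-2z_B)g\le\max(12g,\,4+8g,\,4s_0+4g,\,4+4s_0)\le4a.
\]
Both estimates contradict \eqref{P}.
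\end{proof}

Consequently $\deg N<8$. Hence $\mult_PN<4$, and $\mu_L(N)<4$ for every line $L$.

\begin{lemma}\label{lemma:fat}
If a line $L_0$ is followed in \eqref{P}, assume that $z_{L_0}\le4$ and put $\mu_\circ=\mu^P_{L_0}(N)$. Otherwise put $\mu_\circ=\mult_PN$. Then $\lambda+\mu_\circ>8$. If moreover $\mult_PZ<6$, then a line $L_0$ is followed, and
\[
z_{L_0}>3,\qquad\mu_\circ>2,\qquad\rho<2v(I_{L_0}).
\]
\end{lemma}

\begin{proof}
Put $m=1$. Put $s=w(\bar L_0)$, or $s=1$ if no line is followed, and write $a=1+s+\zeta$. Then
\[
0<E\le\lambda+w_s(\bar N)-8-(4-z_{L_0})(s-1)-(4-\mult_PN)\zeta.
\]
Since $w_s(\bar N)\le\mu_\circ$, the first claim follows.

Suppose that $\mult_PN<\nu:=6-\lambda$. Then $0<\nu<2$, $\mu_\circ>2$, and $w_s(\bar N)\le\min(s\nu,3+\nu/2)$. Hence
\[
E+(4-z_{L_0})(s-1)+2\zeta\le\min\Big((s-1)\nu-2,\;1-\frac\nu2\Big)\le\frac{2s-4}{2s-1}<1.
\]
So $s>2$, $z_{L_0}>3$ and $\zeta<\frac12$. If $\rho\ge2s$, then \eqref{P} gives
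\[
E>\frac{(s-1-\zeta)^2}{2s}\ge\frac{2s-4}{s}-\zeta,
\]
which contradicts the previous display.
\end{proof}

\subsection{Estimates at a line}

Let $L\ni P$ be a line such that $v(I_K)\le v(I_L)=1$ for all lines $K\ni P$. We claim that
\begin{equation}\label{equation:gamma}
\mu_L(N)=4-\eps>3\quad\Longrightarrow\quad v(\cS_L)<3+\eps.
\end{equation}
Indeed, $\lambda\le12-2\mu_L(N)=4+2\eps$. So $E\le\lambda+(4-\eps)(a-1)-4a\le\eps(3-a)$, and Lemma~\ref{lemma:depth}(1) applies.

\begin{lemma}\label{lemma:line}
Let $L\ni P$ be a line without a tangent neighbour, and let $\Theta$ be the total coefficient of its neighbours. Assume that the neighbours through $P$ have coefficients at most $4$. Assume also one of the following:
\begin{itemize}
\item $\gamma$ is not followed in \eqref{L};
\item the branches of $N$ tangent to $\gamma$ at $o$ have total multiplicity at most $3$;
\item $\Theta+2\mu_L(N)\le9$.
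\end{itemize}
Then $\Theta+\mu'>7$, where $\mu'$ is $\mu_L(N)$, or $\mu_{L+K}(N)$ for a neighbour $K\ni P$.
\end{lemma}

\begin{proof}
Put $m=1$ in \eqref{L}. If $\gamma$ is not followed, evaluate at the point where the path leaves the neighbours. This gives the claim.

Let $\gamma$ be followed, up to $u=v(\cS_L)>1$. If the slope is at most $4$, the claim holds at $s=1$. Otherwise $\mu_L(N)=4-\eps>3$ and $\Theta\le1+2\eps$. At $s=u$ we get $(1-\eps)u+\Theta>4$, so $u>3+\eps$. The other lines $K\ni P$ are transversal to $\cS_L$, so $v(I_K)\le1$. This contradicts \eqref{equation:gamma}.
\end{proof}

\begin{lemma}\label{lemma:tangent}
Let $L'\ni P$ be a line with a tangent neighbour $L$, and let $\theta$ be the total coefficient of its other neighbours. Assume that the neighbours through $P$ have coefficients at most $4$, and that $z_{L'}>4$ or $P\in L$. Put $v(I_{L'})=1$, $k=\min(v(\cS_{L'}),2)$, $\mu=\mu_{L'}(N)$ and $\mu^*=\mu^*(N)$. Then one of the following holds:
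\begin{enumerate}
\item $z_L+\theta+\mu_{L'+K}(N)>7$ for an ordinary neighbour $K\ni P$;
\item $k(z_L-3)+\theta+\min(k\mu,\mu^*)>4$;
\item $P\in L$ and $2z_L+\theta+\mu^*>10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{L} for $L'$. The image of $L$ has contact $2$ with $\gamma$, and its ideal pulls back to $I_L\cap I_{2L'}$. So $\bar N\cdot\bar L=\mu^*$, and $L$ is followed beyond $s=2$ only if $P\in L$. In that case we get (3). If an ordinary neighbour is followed, we get (1).

In the remaining case we get (2) at $s=k$, unless $u=v(\cS_{L'})>2$ and branches of $N$ of total multiplicity more than $3$ are followed beyond $s=2$. Suppose that this happens. Then $\mu=4-\eps>3$ and $\mu^*>6$.

If $P\in L$, then $\mult_PZ\le\lambda+\mu_L(N)<6$ by Lemma~\ref{lemma:degree}(2). So $L$ is not followed in \eqref{P}, by Lemma~\ref{lemma:fat}. Hence $v(I_K)\le1$ for all lines $K\ni P$, whether or not $P\in L$.

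If $z_{L'}\le4$, then $P\in L$, and Lemma~\ref{lemma:fat} gives $u\le\rho<2$, a contradiction. If $z_{L'}>4$, then $z_L+\theta<2\eps$. At $s=u$ we get $(1-\eps)u+2(z_L+\theta)>4$, so $u>4$. This contradicts \eqref{equation:gamma}.
\end{proof}

\begin{lemma}\label{lemma:pair}
Let $L\ni P$ be a line with a neighbour $L'$, and put $R=Z-z_LL-z_{L'}L'$.
\begin{enumerate}
\item If $L'$ is ordinary, then $\mu_{L+L'}(R)>4$ or $\mu_{L+L'}(N)>3$.
\item If $L'$ is ordinary or double, then $z_L<4$ or $z_{L'}<4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails. Put $m=1$ and $s=a-1$ in \eqref{C}. Then $w(D)\le4s$, so $w(\Delta)>4$. Hence $w(D_K)\le2$ for all lines $K$. This gives $w(\Delta+D)\le s+3s+2<4a$, a contradiction.

Suppose that (2) fails. Then $r=\deg R\le4$ and $z_{L'}+r\le8$. For ordinary $L'$ this contradicts (1), since $\mu_{L+L'}(N)\le\frac23r$. For double $L'$ we use Lemma~\ref{lemma:ramified}. We have $w(D)+z_{L'}j\le8j+4\eta$, so $w(\Delta)>4m$. Then $j=m$, $\eta>3m$, and $w(D_K)\le2m$ for all lines $K$. Therefore $w(D)\le\frac23r(2m+\eta)$, and
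\[
w(\Delta+D)+z_{L'}j\le\tfrac{31}{3}m+\tfrac{11}{3}\eta<12m+4\eta.
\]
This contradicts Lemma~\ref{lemma:ramified}(1).
\end{proof}

\subsection{Lines with large coefficient}

\begin{proposition}\label{proposition:heavy}
Every line through $P$ has coefficient at most $4$ in $Z$.
\end{proposition}

\begin{proof}
Suppose that $L_0\ni P$ has coefficient $4+\delta$ with $\delta>0$. Let $L_1,L_2,\ldots$ be its neighbours, with coefficients $z_i$ of sum $\Theta$. A non-ordinary neighbour, if there is one, is $L_1$, and then we put $\theta=\Theta-z_1$. Let $R$ be the rest of $Z$, and put $r=\deg R$, $\mu=\mu_{L_0}(R)$ and $\mu_i=\mu_{L_0+L_i}(R)$. Then
\begin{equation}\label{equation:basic}
\Theta+r=8-\delta,\qquad\mu+\mu_i\le r,\qquad\mu_i+\mu_l\le r\quad(i\ne l).
\end{equation}
By Lemma~\ref{lemma:pair}(2), we have $z_i<4$ unless $L_i$ is tangent and misses $P$.

\medskip
\textbf{Step 1.} We prove that
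\begin{equation}\label{equation:seven}
\Theta+\tfrac23\deg N>7.
\end{equation}
Suppose not. By Lemma~\ref{lemma:line}, the neighbour $L_1$ is tangent. So Lemma~\ref{lemma:tangent} applies, and its case (2) or (3) holds. In case (2), the inequality $k(z_1+\mu-3)+\theta>4$ fails with $k$ replaced by $1$, so it holds with $k$ replaced by $2$. Thus in both cases
\[
2z_1+\theta+\max(2\mu,\mu^*)>10.
\]
By Lemma~\ref{lemma:degree}, the maximum is at most $r$ and at most $2r-2\mu_1$. Hence
\[
z_1>2,\qquad\theta+2\mu_1<6-2\delta.
\]

We have $z_l+\mu_1\le4$ for all $l\ne1$. Otherwise \eqref{equation:basic} would give $\Theta-z_l+\mu_l<4$, hence $\mu_l<2$, against Lemma~\ref{lemma:pair}(1). Also $1+\mu_1\le4$.

Apply Lemma~\ref{lemma:ramified} with $(L,L')=(L_1,L_0)$. At most one of the curves $\Delta$ and $D_{L_l}$ has value greater than $m$. So the coefficient of $\eta$ in our bound for $w(\Delta+D)$ is at most $4$, and we obtain
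\begin{equation}\label{equation:kappa}
(\theta-3)m+\kappa j>0,\qquad\text{where }\kappa=\delta+2\mu_1-4.
\end{equation}
Here $\kappa<2-\delta-\theta$ and $j\ge m$. Hence $\kappa>0$, $\theta<2-\delta$, and
\[
j>\frac{3-\theta}{\kappa}\,m\ge\frac{3m}{2-\delta}.
\]
Normalize $v$ as in Lemma~\ref{lemma:ramified}(4).

Suppose that $P$ is not special. Then $m=1$, and the log discrepancy of $v$ on $X_{L_1}$ is $4+\alpha$ with $\alpha>\frac32\delta$. We have $\max(1,\theta)+\mu_1\le4-\delta$. So Lemma~\ref{lemma:depth}(2) applies on $X_{L_1}$, with $h=\delta$. It gives $\xi<1$ and
\[
8\alpha(1-\xi)\le(\alpha+2-2\xi)^2<(3+\alpha)\delta(1-\xi)\le4\alpha(1-\xi),
\]
which is absurd.

Suppose that $P$ is special. Then case (2) of Lemma~\ref{lemma:tangent} holds, with $k>1$. Since $z_1+\mu\le8-\delta-\theta-\mu_1$, it gives
\[
\kappa<6-\frac8k-\delta-\frac{2(k-1)}k\theta\le(k-1)(2-\delta-\theta).
\]
As $m\ge k-1$, we get $j>3/(2-\delta)$, and so $A>3+\frac32\delta$. But $P$ lies on no other line, and $\mu<3-\delta$. Lemma~\ref{lemma:depth}(2) with $h=1+\delta$ gives $\xi<\delta$ and
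\[
3(A-2)<1+4\delta+(3-4\delta)\xi\le2+4\delta.
\]
This contradiction proves \eqref{equation:seven}.

\medskip
\textbf{Step 2.} Let $r'$ be the total coefficient of the lines in $R$. By \eqref{equation:seven}, we have $\delta+r'+\frac13\deg N<1$. Hence $\mu_i\le r'+\frac23\deg N<2-2\delta$ for all $i$. As in Step~1, Lemma~\ref{lemma:pair}(1) gives
\begin{equation}\label{equation:four}
z_l+\mu_i\le4\quad\text{for all ordinary $L_l$ and all $i\ne l$}.
\end{equation}

Place the weight $z_l$ at $e_l\in\Pi$, and the weight $1$ at $e_0$. For an ordinary neighbour $L_i$, let $\tau_i$ be $\mu_i$ plus the largest total weight of the other points on a line through $e_i$. Put $g_i=z_i+r-\mu_i$.

In \eqref{C} for $L_0+L_i$, the divisor $\Delta+D$ has multiplicity $9-\delta-g_i$, and its slope is at most $\tau_i$. With $s=a/m-1$, we get
\begin{equation}\label{equation:g}
(s-1)(\tau_i-4)>\delta+g_i-1.
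\end{equation}
In particular, $g_i<1-\delta$ whenever $\tau_i\le4$. On the other hand, there are at least four ordinary neighbours, so \eqref{equation:basic} gives
\begin{equation}\label{equation:sum}
\sum_{L_i\ \mathrm{ordinary}}(g_i-z_i)\ge2r.
\end{equation}

\medskip
\textbf{Case 1.} \emph{The neighbour $L_1$ is tangent.}
By \eqref{equation:four}, the inequality \eqref{equation:kappa} holds again, now with $\kappa<0$. So $\theta+\kappa>3$, that is, $z_1+r-2\mu_1<1$. For $i\neq1$ this gives $1+z_1+\mu_i<2+\mu_1<4$, so $\tau_i\le4$. Using \eqref{equation:sum}, we obtain the contradiction
\[
8-\delta=\Theta+r\le(z_1+r-2\mu_1)+\sum_{i\ne1}g_i<1+7(1-\delta).
\]

\medskip
\textbf{Case 2.} \emph{The neighbour $L_1$ is double.}
Apply Lemma~\ref{lemma:ramified} with $(L,L')=(L_0,L_1)$. By its part (2), any two of the curves $2J$, $\Delta$ and $D_{L_l}$, $l\neq1$, generate the same ideal. Normalize the value of this ideal to be $1$, and put $s+1=m+2j+\eta$.

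Then $m\ge\frac12$, so $w(D_R)\le(s+\frac12)\mu_1$. At most one of the listed curves has value greater than $1$, and this value is at most $s$. The numbers $\frac12z_1+\mu_1$, $1+\mu_1$ and $z_l+\mu_1$ are at most $4$. So part (1) gives $\theta+\frac12z_1+\frac32\mu_1>7$, that is,
\[
z_1+2r-3\mu_1<2(1-\delta).
\]
For $i\ne1$ this gives $z_1+\mu_i<2+\mu_1<4$, so $\tau_i\le4$. Using \eqref{equation:sum}, we obtain the contradiction
\[
8-\delta\le(z_1+2r-3\mu_1)+\sum_{i\neq1}g_i<8(1-\delta).
\]

\medskip
\textbf{Case 3.} \emph{All neighbours are ordinary.}
If all $\tau_i\le4$, then $8-\delta\le\sum g_i<8(1-\delta)$. So some $\tau_i$ exceeds $4$. By \eqref{equation:four}, the point $e_i$ belongs to the unique collinear triple.

Suppose that this triple is $e_0,e_1,e_2$, with $z_1\ge z_2$. Then $z_1>1$. Use \eqref{C} for $L_0+L_1$, with $m=1$. Since $D_{L_2}\cdot\Delta=2$, the slope exceeds $4$ only while both curves are followed, and this requires $s\le2$. So for some $s\in[1,2]$ we have
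\[
s(1+z_2+\mu_1)+\Theta-z_1-z_2>4(s+1).
\]
At $s=1$ the left side is $9-\delta-g_1<8$. At $s=2$ it is at most $2+\Theta+2\mu_1\le10+\mu_1<12$. This is a contradiction.

Suppose that the triple is $e_1,e_2,e_3$, with $g_1\ge g_2,g_3$. By \eqref{equation:basic}, we have $z_k+z_l+\mu_i\le2g_1$ whenever $\{i,k,l\}=\{1,2,3\}$. Hence $g_1>2$. Put $v(I_{L_0})=1$ and $h=\tau_1-4$. Since $s\le A-1$, the inequality \eqref{equation:g} gives $h>0$ and
\[
(A-2)h>1+\delta.
\]
Put $\theta'=\Theta-z_1-z_2-z_3$. Then $h=4-\delta-g_1-\theta'$ and $h\le2g_1-4$. So $3h\le4-2\delta$, and $\delta+h<\frac74$.

At most one neighbour passes through $P$, and $z_i+\mu\le g_i$. So $\mu^P_{L_0}(Z-z_{L_0}L_0)\le g_1+\theta'=4-\delta-h$. Lemma~\ref{lemma:depth}(2), with $\delta+h$ in place of $h$, gives $3(A-2)<1+7\delta/(\delta+h)$. Therefore
\[
(A-2)h<\frac h3+\frac73\cdot\frac{\delta h}{\delta+h}\le\frac h3+\frac{7}{75}(9\delta+4h)=\frac{53}{75}h+\frac{21}{25}\delta<1+\delta.
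\]
This contradiction completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:lc}}

By Lemma~\ref{lemma:lambda} and Proposition~\ref{proposition:heavy}, two or three lines pass through $P$, each with coefficient at most $4$. By Lemma~\ref{lemma:fat}, we have $\lambda+\mu_\circ=8+\eps$ with $\eps>0$.

\medskip
\textbf{Case 1.} \emph{Exactly two lines $L,L'$ pass through $P$, and $L$ is tangent to $\cS_{L'}$.}

Let $z,z'$ be their coefficients, and let $\theta,\theta'$ be the total coefficients of their other neighbours. All multiplicities in this case refer to $N$. Since $\eps>0$, we have $\theta'<4$. Case (2) or (3) of Lemma~\ref{lemma:tangent} holds, and each gives
\[
2z+\theta'+\max(2\mu_{L'},\mu^*)>10.
\]
Each also shows that $z\ge3$ or $z+\theta'+\mu^*>7$. In the latter event $z'+\theta+\mu_L<5$ by Lemma~\ref{lemma:degree}(2). In both events $z'+\theta+2\mu_L\le9$. So Lemma~\ref{lemma:line} gives
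\[
z'+\theta+\mu_{L+L'}>7.
\]
By Lemma~\ref{lemma:degree}, we have $\max(2\mu_{L'},\mu^*)+2\mu_{L+L'}\le2\deg N$. Adding twice the second display to the first, we get $2\deg Z>24$, which is absurd.

\medskip
\textbf{Case 2.} \emph{Exactly two lines $L_0,L_1$ pass through $P$, and they are ordinary neighbours.}

Let $z_0,z_1$ be their coefficients. If one of them is followed in \eqref{P}, let it be $L_0$. The rest $R$ of $Z$ has degree $r=12-\lambda$. Lemma~\ref{lemma:degree} gives
\[
\mu_\circ\le\mu_{L_0+L_1}(R)\le r-\mu_\circ=4-\eps.
\]
Put $v(I_{L_0+L_1})=1$. Then \eqref{C} gives $a-1\ge w(\Delta)>4+\eps(a-1)$. Hence $\eps<1$ and $A>5+4\eps$. In the coordinates at the node, we get
\[
v(x_3)=1,\qquad v(x_1)+v(x_2)>4+4\eps.
\]
From now on, $w$ and $a$ refer to \eqref{P}.

Suppose that $\min(v(x_1),v(x_2))\le1$. Then $\rho>3+4\eps$. Put $c=v(\fm_P)$, $b=v(I_{L_0})$ and $a=b+\xi$. Then $c\le b\le1$ and $\xi\ge c$. By \eqref{equation:tree},
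\[
E\le(z_0-4)b+z_1c+(\mu_\circ-4)\xi\le\eps c-\eps(\xi-c)\le\eps(3-a).
\]
This contradicts Lemma~\ref{lemma:depth}(1).

So $v(x_1),v(x_2)>1$. Then $m=1$, and the center of $v$ on the blow up of $P$ is the direction tangent to both $\cS_{L_0}$ and $\cS_{L_1}$. No line is followed, and by Lemma~\ref{lemma:general}(2) no conic is followed. Put $a=2+\eta$ and $\eps'=4-r/2>0$. From \eqref{equation:tree} and \eqref{equation:third} we get
\[
E\le\eps-\eps'\eta,\qquad E\le\eps'-\tfrac43\eta.
\]
Since $E>0$, it follows that $E\le\eps-\frac43\eta^2$ and $\eps>\frac43\eta^2$. But \eqref{P} gives $E>\frac34A-\frac74a>\frac14+3\eps-\frac74\eta$. Therefore $4\eta^2-\frac74\eta+\frac14<0$, which has no real solution.

\medskip
\textbf{Case 3.} \emph{Three lines $L_0,L_1,L_2$ pass through $P$.}

All their neighbours are ordinary. Let $z_i$ be the coefficient of $L_i$, let $\theta_i$ be the total coefficient of its neighbours missing $P$, and let $u_i\in\PP(T)$ be its direction. If a line is followed in \eqref{P}, let it be $L_0$.

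We first show that, after possibly exchanging $L_1$ and $L_2$, the curve $D_{L_2}$ is not followed beyond $s=2$ in \eqref{C} for $L_0+L_1$. In suitable coordinates at the node, with $\cS_{L_0}=\{x_1=0\}$, the pull-back of $D_{L_2}$ is given by $x_1x_2-x_3^2$. Its tangent cone $\Phi_2$ is the conic through $u_0,u_1,u_2$ that touches $\PP(T_P\cS_{L_0})$ and $\PP(T_P\cS_{L_1})$. After the exchange we get a similar function $x_1x_2'-x_3'^2$ and a conic $\Phi_1$. By Lemma~\ref{lemma:general}(3) the two conics are distinct, so $\Phi_1\cdot\Phi_2=2u_0+u_1+u_2$.

Suppose that both curves are followed beyond $s=2$. Then in each of the two functions the two terms have the same value, and the function has a larger value. So the center of $v$ in $\PP(T)$ lies on $\Phi_1\cap\Phi_2$, and by our numbering it is $u_0$. Then $v(x_2)<v(x_3)<v(x_1)$. The leading coefficients of $x_2'$ in $x_2$ and of $x_3'^2$ in $x_3^2$ must therefore agree. This means that $\Phi_1$ and $\Phi_2$ have contact at least $3$ at $u_0$, which is false.

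Let $N'$ be obtained from $N$ by deleting the conics through $P$. In \eqref{C} for $L_0+L_1$, let $\tau$ be the total multiplicity of the branches of $D$ that stay with $\Delta$ beyond $s=2$. By Lemma~\ref{lemma:general}(3), they all come from $N'$. We claim that $\tau\le3$.

The members of the pencil in Lemma~\ref{lemma:general}(3) have a triple point at $P$ and degree $1$ on the lines of $\cS_{L_i}$. So they contain $2L_0$ and $2L_1$, and at $P$ they lie in $\fm_P\cdot(x_1x_2,x_3^2)$. Hence
\[
2\tau+\mult_PN'\le\deg N',\qquad3\mult_PN'\le\deg N'.
\]
If $\tau>3$, then $\mult_PZ<6$. Lemma~\ref{lemma:fat} then gives $z_0>3$ and $\mu_\circ>2$. So Lemma~\ref{lemma:line} applies to $L_0$. Since $\mu'+\mu_\circ\le\deg N$, it gives $z_0+\mu_\circ<5$, which is absurd. This proves the claim.

Also $\theta_0+\theta_1+\mu_{L_0+L_1}(N)\le12-\lambda-\mu_\circ<4$. So the slope in \eqref{C} is at most $4$ beyond $s=2$. Thus $s\mult(\Delta+D)>4(s+1)$ for some $s\le2$, and
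\begin{equation}\label{equation:five}
z_2+\theta_0+\theta_1+\mu_{L_0+L_1}(N)>5.
\end{equation}

Finally, Lemma~\ref{lemma:line} applies to $L_2$. Indeed, if $L_0$ is followed in \eqref{P}, then $\gamma$ is not followed in \eqref{L} for $L_2$. Otherwise $\mult_PZ>8$, so $\deg N'<6$ and $\mu_{L_2}(N')<3$, while the conics through $P$ are not tangent to $\gamma$. Therefore, for $i=0$ or $i=1$,
\[
z_0+z_1+\theta_2+\mu_{L_i+L_2}(N)>7.
\]
Lemma~\ref{lemma:degree}(1) for $L_i$ gives $\mu_{L_0+L_1}(N)+\mu_{L_i+L_2}(N)\le\deg N$. Adding \eqref{equation:five}, we obtain $\deg Z>12$.

All three cases are impossible. This proves Theorem~\ref{theorem:lc}, and hence Theorem~\ref{theorem:main}.

\end{document}
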